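\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ta}{\tilde{\alpha}}
\newcommand{\tb}{\tilde{\beta}}

\begin{document}
\title[Actions of amenable groups]{Actions of amenable groups on the Razak-Jacelon algebra and other stably finite C$^*$-algebras}
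\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all $\W$-absorbing actions, outer or not, of countable discrete amenable groups on the Razak-Jacelon algebra $\W$ and on $\W\otimes\K$ up to cocycle conjugacy. An outer action is $\W$-absorbing exactly when it is $KK^\Gamma$-contractible, which is automatic for torsion-free groups. More generally, we show that outer actions on simple separable nuclear $\mathcal{Z}$-stable C$^*$-algebras with traces are classified by $KK^\Gamma$-theory together with the action on the tracial completion. Neither strong outerness nor the UCT is assumed.
\end{abstract}
\maketitle

\section*{Introduction}

Ocneanu \cite{Oc} proved that an action $\delta$ of a countable discrete amenable group $\Gamma$ on the injective II$_1$ factor is determined up to cocycle conjugacy by two invariants: the subgroup $N(\delta)$ of elements that act by inner automorphisms, and the characteristic invariant $\Lambda(\delta)$. For finite groups this is due to Jones \cite{Jones}, who also obtained a classification up to conjugacy by adding the inner invariant $i(\delta)$. We prove C$^*$-algebraic versions of these theorems.

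An action $\alpha$ on the Razak-Jacelon algebra $\W$ extends to an action $\ta$ on the injective II$_1$ factor. Following Nawata \cite{Na8}, we call $\alpha$ \textit{$\W$-absorbing} if it is cocycle conjugate to an action of the form $\beta\otimes\id_{\W}$. The main theorem of \cite{Na8} says that Jones' invariants of $\ta$ classify outer $\W$-absorbing actions of finite groups. For infinite groups, Nawata treated strongly outer actions (those with $\ta$ outer) which are $\W$-absorbing \cite{Na5}, strongly outer actions of certain torsion-free groups \cite{Na7}, and recently all outer actions of $\mathbb{Z}$ \cite{Na9}. Our first result removes both finiteness and outerness from the classification up to cocycle conjugacy in \cite{Na8}. Throughout the paper, $\Gamma$ is a countable discrete amenable group with identity $\iota$.

\begin{thmA}
(Theorem \ref{thm:A} and Proposition \ref{pro:model}.) \ \\
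Let $\alpha$ and $\beta$ be $\W$-absorbing actions of $\Gamma$ on $\W$, not necessarily outer. \ \\
(1) They are cocycle conjugate if and only if
$(N(\alpha),N(\ta),\Lambda(\ta))=(N(\beta),N(\tb),\Lambda(\tb))$.
The same holds on $\W\otimes\K$ after adding the module to the invariant. All possible values of these invariants occur. \ \\
(2) If $\Gamma$ is finite, they are conjugate if and only if, in addition, $i(\ta)=i(\tb)$.
\end{thmA}

The second result explains the hypothesis of $\W$-absorption and weakens it.

\begin{thmB}
(Theorem \ref{thm:B1} and Theorem \ref{thm:B2}.) \ \\
Let $\alpha$ and $\beta$ be outer actions of $\Gamma$ on $\W$. \ \\
(1) $\alpha$ is $\W$-absorbing if and only if it is $KK^\Gamma$-contractible, if and only if its restrictions to finite subgroups are $\W$-absorbing. In particular, if $\Gamma$ is torsion-free, then $(N(\ta),\Lambda(\ta))$ classifies all outer actions up to cocycle conjugacy. \ \\
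(2) Assume only that the restrictions of $\alpha$ to the finite subgroups of $N(\ta)$ are $\W$-absorbing; this holds if $\alpha$ is strongly outer. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if they are $KK^\Gamma$-equivalent and $(N(\ta),\Lambda(\ta))=(N(\tb),\Lambda(\tb))$.
\end{thmB}

The paper \cite{Na8} asks for a stably finite counterpart of the Gabe-Szab\'o classification \cite{GS2} of outer actions on Kirchberg algebras. Gardella \cite{Ga} has recently obtained one for strongly outer actions on unital algebras. For amenable groups we treat all outer actions, with no absorption hypothesis. Below, $\overline{A}$ is the tracial completion of Section \ref{sec:tr}; for a monotracial algebra it is the associated II$_1$ factor.

\begin{thmC}
(Theorem \ref{thm:C}.) \ \\
Let $\alpha$ and $\beta$ be outer actions of $\Gamma$ on non-unital simple separable nuclear $\mathcal{Z}$-stable C$^*$-algebras $A$ and $B$ with nonzero traces. They are cocycle conjugate if and only if there exist a tracial cocycle conjugacy $(\vartheta,U)$ from $\overline{A}$ onto $\overline{B}$ and an invertible element $\kappa\in KK^\Gamma(A,B)$ whose image in $KK^\Gamma(A,\overline{B})$ is $[(\vartheta|_A,U)]$. The same holds for unital algebras if we also require that $\kappa_*[1_A]=[1_B]$ and that $\vartheta$ identifies the tracial states of $A$ with those of $B$.
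\end{thmC}

Theorem C applies in particular to every outer action on $\W$. Its invariant is less explicit than those of Theorems A and B: we do not compute $KK^\Gamma(A,\overline{B})$ in general, and we do not classify actions on completions with several traces. For strongly outer actions on unital UCT algebras, \cite{Ga} replaces $(\vartheta,U)$ by a map of trace simplices. It also covers amenable actions of groups with the Haagerup property, which we do not consider.

We lift maps through the trace-kernel extension, following Schafhauser \cite{Sc1} and \cite{CGSTW}. The scheme of the proof of Theorem C (lift with a prescribed class, compare with reindexings, intertwine) is the one used in \cite{Ga}, and its last step follows the idea of \cite{Sc2}. The key ingredient is an absorption theorem (Theorem \ref{thm:abs}) that needs no outerness at the tracial level. It is in the spirit of \cite{EK}, and it combines excision with Kishimoto's lemma as in the theory of property (SI) \cite{MS,Sz1}.

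Section \ref{sec:pre} fixes notation and states the results we use. Section \ref{sec:mod} realizes the invariants of Theorem A. Section \ref{sec:abs} proves the absorption theorem, Section \ref{sec:lift} applies it to lifts, and Section \ref{sec:cla} contains the classification.

\section{Preliminaries}\label{sec:pre}

\subsection{Actions and their invariants}
For an action $\alpha$ on $A$, let $N(\alpha)$ be the group of those $g$ for which $\alpha_g$ is implemented by a unitary in $M(A)$. For actions on simple C$^*$-algebras, or on factors, we have $N(\alpha\otimes\beta)=N(\alpha)\cap N(\beta)$. Indeed, a nonzero slice of a unitary implementing $\alpha_g\otimes\beta_g$ is a multiple of a unitary implementing $\alpha_g$.

Traces are densely finite and lower semicontinuous. If $A$ has a unique trace $\tau$ up to scalars, then $\ta$ is the extension of $\alpha$ to $\pi_\tau(A)''$, and the \textit{module} is defined by $\tau\circ\alpha_g=\mathrm{mod}(\alpha)_g\tau$. For an action $\delta$ on a factor, write $\delta_h=\Ad(V_h)$ for $h\in N(\delta)$. Then $\Lambda(\delta)\in\Lambda(\Gamma,N(\delta))$ is the class of the pair $(\lambda,\mu)$ given by $\delta_g(V_{g^{-1}hg})=\lambda(g,h)V_h$ and $V_hV_k=\mu(h,k)V_{hk}$. See \cite{Jones} or \cite[Section 1.2]{Na8} for this and for $i(\delta)$. Besides the theorems of Ocneanu and Jones stated above, we use that $(N,\Lambda,\mathrm{mod})$ classifies actions of $\Gamma$ on the injective II$_\infty$ factor up to cocycle conjugacy \cite[Chapter 2]{Oc}.

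Let $A$ be simple, separable and nuclear with a unique trace up to scalars. Then $A\otimes\W\otimes\K\cong\W\otimes\K$, and $A\otimes\W\cong\W$ if the trace is bounded \cite{CE,EGLN}. In particular, a $\W$-absorbing action $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\W$. It is also $KK^\Gamma$-contractible, because $KK(\W,\W)=0$.

\subsection{Tracial completions}\label{sec:tr}
Let $A$ be simple, separable, nuclear and $\mathcal{Z}$-stable with a nonzero trace. Fix a nonzero positive element $h$ of the Pedersen ideal, and let $\Delta_A$ be the set of traces with $\tau(h)=1$. The Pedersen ideal is algebraically simple, so each of its nonzero positive elements is bounded and bounded away from zero on $\Delta_A$. We use strict comparison in the following form (\cite{Ro2} and \cite[Proposition 6.2]{ERS}): if $a,b\in A_+$ and $\sup_{\Delta_A}d_\tau(a)<\inf_{\Delta_A}d_\tau(b)$, then for every $\eta>0$ there is $s\in A$ with $s^*s=(a-\eta)_+$ and $ss^*\in\overline{bAb}$.

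Put $\|y\|_{2,\tau}:=\tau(y^*y)^{1/2}$,
$$
\nu_\tau(x):=\inf_{y\in A}\big(\|x-y\|+\|y\|_{2,\tau}\big)=\inf_{\eta\geq0}\big(\eta+\|(|x|-\eta)_+\|_{2,\tau}\big),
$$
and $\nu:=\sup_{\tau\in\Delta_A}\nu_\tau$. The two infima agree by the inequality $\mu_t(x)\leq\mu_t(y)+\|x-y\|$ for generalized singular values \cite{FK}. The first formula shows that $\nu_\tau$ is a $*$-invariant seminorm with $\nu_\tau\leq\|\cdot\|$ and $\nu_\tau(axb)\leq\|a\|\nu_\tau(x)\|b\|$. The second gives
\begin{equation}\label{eq:nu}
\inf_{\tau\in\Delta_A}\nu_\tau(x)>0\ \text{ if } x\neq0,\qquad
d_\tau((|x|-2\eta)_+)\leq\nu(x)^2/\eta^2\ \text{ if }\nu(x)<\eta .
\end{equation}
Another choice of $h$ gives an equivalent norm $\nu$, so automorphisms are $\nu$-bounded.

The \textit{tracial completion} $\overline{A}$ is the C$^*$-algebra of bounded $\nu$-Cauchy sequences modulo the $\nu$-null ones. The seminorms above, and all actions, extend to it. A \textit{tracial cocycle conjugacy} is a cocycle conjugacy $(\vartheta,U)$ between the actions on $\overline{A}$ and $\overline{B}$ such that $\vartheta$ and $\vartheta^{-1}$ are $\nu$-bounded.

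If $A$ is unital, $\overline{A}$ is the usual uniform tracial completion. Suppose that $\Delta_A=\{\tau\}$ and put $M:=\pi_\tau(A)''$. The Kaplansky density theorem identifies $\overline{A}$ with the norm closure of $\{x\in M\mid\tau(x^*x)<\infty\}$, which is $M$ if $\tau$ is bounded. In this case every cocycle conjugacy of the factors restricts to a tracial cocycle conjugacy.

\subsection{Fell bundles}
A \textit{bundle} is a Fell bundle $\cY=(\cY_g)_{g\in\Gamma}$. Elements of a bundle are always homogeneous. A \textit{morphism} is a degree preserving, fiberwise linear, multiplicative and $*$-preserving map; it is automatically contractive. Let $M(\cY)$ be the multiplier bundle, $U(\cY)$ the group of unitaries in $1+\cY_\iota$, and $U_0(\cY)$ its identity component. For a $\Gamma$-algebra $Y$ we regard $Y\rtimes\Gamma$ as the bundle $(Y\lambda_g)_g$. The formula $\Theta(a\lambda_g)=\vartheta(a)u_g\lambda_g$ identifies bundle isomorphisms $\Theta\colon A\rtimes\Gamma\to B\rtimes\Gamma$ with cocycle conjugacies $(\vartheta,u)$.

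Let $L$ be a separable $\Gamma$-graded Hilbert space, with an orthonormal basis of degrees $d_i$. Let $K_L(\cY)$ be the bundle whose fiber at $g$ is the closed span of the spaces $e_{ij}\otimes\cY_{d_i^{-1}gd_j}$. We write $K(\cY)$ if $L$ is clear. A \textit{representation over $\cY$} is a morphism into some $M(K_L(\cY))$. In a direct sum $y\oplus T$ with $y\in M(\cY)$, the first summand acts on $\mathbb{C}$, placed in degree $\iota$.

Let $\cY_\infty$ be the bundle with fibers $\ell^\infty(\cY_g)/c_0(\cY_g)$, and let $j\colon\cY\to\cY_\infty$ be the constant embedding. A map $r\colon\mathbb{N}\to\mathbb{N}$ tending to infinity gives a \textit{reindexing} $r^*((y_k)_k)=(y_{r(k)})_k$. By the \textit{diagonal argument} we mean the following form of Kirchberg's $\varepsilon$-test \cite[Lemma A.1]{Kir}. Consider countably many conditions $\limsup_kf_{m,k}(y_k)=0$ on a sequence $(y_k)_k$, where $f_{m,k}\geq0$. If any finitely many can be satisfied up to any $\varepsilon>0$, then all can be satisfied exactly. To produce a morphism on a separable bundle, we apply this to maps on a countable dense set that is closed under the operations, and extend by continuity.

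\subsection{Equivariant $KK$-theory}
Give $\delta_g\in\ell^2(\Gamma)$ the degree $g$, and put $\hat{\cY}:=K_{\ell^2(\Gamma)}(\cY)_\iota$. The group $\Gamma$ acts on $\hat{\cY}$ through the left regular representation. The functor $\cY\mapsto\hat{\cY}$ is exact, and
\begin{equation}\label{eq:dual}
\hat{\cY}\rtimes\Gamma=K_{\ell^2(\Gamma)}(\cY)
\end{equation}
naturally in $\cY$. Define $KK(\cX,\cY):=KK^\Gamma(\hat{\cX},\hat{\cY})$ for separable $\cX$. If the second variable is not separable, we take the inductive limit over its separable subobjects. For $\cY=Y\rtimes\Gamma$, conjugation by $\mathrm{diag}(\lambda_g)$ identifies $\hat{\cY}$ with $\K(\ell^2(\Gamma))\otimes Y$. Hence $KK(A\rtimes\Gamma,Y\rtimes\Gamma)=KK^\Gamma(A,Y)$. Kasparov products are written from left to right.

A morphism $\varphi$ has a class $[\varphi]$, which does not change under conjugation by a unitary of degree $\iota$. Two morphisms $\varphi,\psi$ on $\cX$ that agree modulo an ideal $\cY$ have a class $[\varphi,\psi]\in KK(\cX,\cY)$, that of the equivariant quasihomomorphism $(\hat\varphi,\hat\psi)$. This class is natural, is additive under direct sums, maps to $[\varphi]-[\psi]$, and satisfies $[\varphi,\psi]+[\psi,\chi]=[\varphi,\chi]$. The corner embedding $\cY\to K_{\mathbb{C}\oplus L}(\cY)$ becomes an equivariant full corner embedding under our functor, so it is a $KK$-equivalence. Thus a \textit{pair over $\cY$}, that is, two representations whose difference has values in $K(\cY)$, has a class in $KK(\cX,\cY)$.

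We need two consequences of the Higson-Kasparov theorem \cite{HK}.
\begin{itemize}
\item[(K1)] If $A$ is separable and nuclear, then $KK^\Gamma_*(A,\cdot)$ sends every extension to a natural six-term exact sequence. Indeed, $A$ is $KK^\Gamma$-equivalent to a proper nuclear $\Gamma$-algebra, and for such algebras the functor is half exact \cite[Proposition 5.7]{KS}.
\item[(K2)] A separable $\Gamma$-algebra that is $KK^H$-contractible for all finite subgroups $H$ is $KK^\Gamma$-contractible \cite[Theorem 8.5]{MN}.
\end{itemize}

The next proposition translates results of Thomsen and of Gabe and Szab\'o.

\begin{pro}\label{pro:su}
Let $\cX$ and $\cY$ be separable bundles. \ \\
(1) Every element of $KK(\cX,\cY)$ is the class of a pair over $\cY$. \ \\
(2) If a pair $(\varphi,\psi)$ over $\cY$ has class zero, then there exist a representation $\theta$ and a continuous path $(w_t)_{t\geq0}$ in $U(K(\cY))$ with $w_0=1$ such that
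$$
\lim_{t\to\infty}\|w_t(\varphi(x)\oplus\theta(x))w_t^*-\psi(x)\oplus\theta(x)\|=0\qquad(x\in\cX).
$$
\end{pro}
\begin{proof}
(1) By \cite[Theorem 3.5]{Th}, an element of $KK^\Gamma(\hat\cX,\hat\cY)$ is given by cocycle representations $(\theta_\pm,y^\pm)$ such that $\theta_+-\theta_-$ and $y^+-y^-$ have values in $\K\otimes\hat\cY$. Put $\Theta_\pm(a\lambda_g):=\theta_\pm(a)y_g^\pm\lambda_g$. Then $\hat\Theta_\pm=\Ad(\mathrm{diag}(y^\pm_g)^*)\circ(\id\otimes\theta_\pm)$. So the Kasparov module of $(\hat\Theta_+,\hat\Theta_-)$ is, up to unitary equivalence and compact perturbation, the amplification of the given one by $\K(\ell^2(\Gamma))$. Hence all elements of $KK(\hat\cX\rtimes\Gamma,\hat\cY\rtimes\Gamma)$ are classes of pairs. Now use (\ref{eq:dual}) and restrict to the corner $e_{\iota,\iota}\otimes\cX$.

(2) Replacing $\cY$ by $K(\cY)$, we may assume that $\varphi$ and $\psi$ map into $M(\cY)$. With trivial cocycles, $(\hat\varphi,\hat\psi)$ is an anchored Cuntz pair of class zero. The stable uniqueness theorem \cite{GS1} gives a cocycle representation $(\theta',y)$ and a path $w_t$ of unitaries in $1+\K\otimes\hat\cY$ with $w_0=1$ such that
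$$
w_t(\hat\varphi\oplus\theta')(a)w_t^*\to(\hat\psi\oplus\theta')(a)\quad\text{and}\quad w_t(1\oplus y_g)\lambda_gw_t^*\to(1\oplus y_g)\lambda_g
$$
in norm. By (\ref{eq:dual}), this is the assertion for $\id\otimes\varphi$ and $\id\otimes\psi$ on $K_{\ell^2(\Gamma)}(\cX)$. On $e_{\iota,\iota}\otimes\cX$ these are $\varphi\oplus0$ and $\psi\oplus0$, and we include the zero summand in $\theta$.
\end{proof}

\section{Model actions}\label{sec:mod}

We adapt the constructions of \cite[Section 1.5]{Jones} and \cite[Section 2]{Na8} to infinite groups.

\begin{pro}\label{pro:model}
Let $N_0\subseteq N$ be normal subgroups of $\Gamma$, and let $\Lambda\in\Lambda(\Gamma,N)$. There is a $\W$-absorbing action $\alpha$ on $\W$ with $(N(\alpha),N(\ta),\Lambda(\ta))=(N_0,N,\Lambda)$. For every homomorphism $m\colon\Gamma\to\mathbb{R}_{>0}$ that is trivial on $N$, there is such an action on $\W\otimes\K$ with module $m$.
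\end{pro}
\begin{proof}
Write $\Lambda=[(\lambda,\mu)]$, and let $\Gamma$ act on $\bigotimes_{\Gamma\times\mathbb{N}}M_2$ by the Bernoulli shift, which is strongly outer. The $\mu$-twisted crossed product $B_1$ by $N$ is simple, nuclear and monotracial \cite{Be1,Be2}. Let $v_h$ be its canonical unitaries. Extend the shift to an action $\sigma$ on $B_1$ by $\sigma_g(v_{g^{-1}hg})=\lambda(g,h)v_h$. Then $\sigma_h=\Ad(v_h)$ for $h\in N$. For $g\notin N$, all Fourier coefficients of a unitary implementing $\tilde\sigma_g$ would vanish by strong outerness of the shift. Thus $N(\sigma)=N(\tilde\sigma)=N$ and $\Lambda(\tilde\sigma)=\Lambda$.

Put $G:=\Gamma/N_0$ and $C:=(\bigotimes_{G\times\mathbb{N}}M_2)\rtimes G$, with canonical unitaries $w_g$. Choose rank one projections $p_n\in M_{2^n}$ and put $u_{g,n}:=(1-p_n)\otimes1+p_n\otimes w_g$. Let $\Gamma$ act on $B_2:=\bigotimes_n(M_{2^n}\otimes C)$ by $\gamma_g:=\bigotimes_n\Ad(u_{g,n})$. Since $\sum_n\|u_{g,n}-1\|_2<\infty$, the products $\bigotimes_nu_{g,n}$ converge to a unitary representation implementing $\tilde\gamma$. If $g\notin N_0$, choose $y\in C$ not commuting with $w_g$. The elements $y_n:=p_n\otimes y$ of the $n$-th factor form a central sequence, and $\|\gamma_g(y_n)-y_n\|$ is a nonzero constant. Hence $N(\gamma)=N_0$. Therefore $\alpha:=\sigma\otimes\gamma\otimes\id_\W$ has the required invariants.

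By \cite{KK}, some simple nuclear crossed product $\mathcal{O}_2\rtimes\mathbb{R}$ has a unique trace up to scalars, and the dual flow scales it nontrivially. Compose this flow with a suitable multiple of $\log m$, and tensor the result with $\alpha\otimes\id_\K$.
\end{proof}

\section{Absorption of representations}\label{sec:abs}

The following setting is in force up to Theorem \ref{thm:lift}. Let $\alpha$ and $\beta$ be actions on non-unital simple separable nuclear $\mathcal{Z}$-stable C$^*$-algebras $A$ and $B$ with nonzero traces, and suppose that $N(\alpha)=N(\beta)=:N_0$. We assume that $N_0$ is trivial or that $A$ and $B$ have unique traces up to scalars.

Fix a tracial cocycle conjugacy, and use it to identify $\overline{A}\rtimes\Gamma$ with $\cD:=\overline{B}\rtimes\Gamma$. We obtain inclusions $i_A$ and $i_B$ of $\cA:=A\rtimes_\alpha\Gamma$ and $\cB:=B\rtimes_\beta\Gamma$ into $\cD$. Put $\nu(d\lambda_g^\beta):=\nu(d)$. The bundle operations are $\nu$-continuous on bounded subsets of the fibers. Let $\cE\subset\cB_\infty$ consist of the sequences that converge in $\nu$ to an element of $\cA$. Taking the limit gives an extension
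$$
0\longrightarrow\cJ\longrightarrow\cE\stackrel{q}{\longrightarrow}\cA\longrightarrow0 ,
$$
where $\cJ$ consists of the $\nu$-null sequences. The setting is symmetric in $\cA$ and $\cB$, and it allows $\cA=\cB$.

For $n\in N_0$ write $\alpha_n=\Ad(V_n)$ with $V_\iota=1$, and put $c_n:=V_n^*\lambda_n^\alpha$. This unitary commutes with $\cD_\iota$. If $N_0$ is nontrivial, factoriality shows that the corresponding unitary for $\beta$ is a scalar multiple of $c_n$. Hence
$$
\cA_n=Ac_n,\quad\cB_n=Bc_n,\quad c_mc_n\in\mathbb{T}c_{mn},\quad\lambda_gc_n\lambda_g^*\in\mathbb{T}c_{gng^{-1}},
$$
and $\lambda_gc_n\lambda_g^*$ is the same for $\lambda^\alpha$ and $\lambda^\beta$. On $K_L(\cY)$ we let $c_n$ act as $\mathrm{diag}(\lambda_{d_i}^*c_n\lambda_{d_i})$. With this convention $c_n$ commutes with all operators of degree $\iota$. \textit{From now on, morphisms and representations are required to satisfy $\varphi(xc_n)=\varphi(x)c_n$.} For outer actions this is no condition.

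Fix a pure state $\omega$ on $A$. Let $(\pi,H)$ be the sum of infinitely many copies of its GNS representation, with cyclic vectors $\xi_1,\xi_2,\dots$. Put $\rho(ac_n):=\omega(a)c_n$, and $\rho:=0$ on $\cA_g$ for $g\notin N_0$. Choose a transversal $R\ni\iota$ for $\Gamma/N_0$, and give $\delta_r\otimes H\subset\ell^2(R)\otimes H$ the degree $r$. For $x\in\cA_g$ and $r\in R$, let $r'\in R$ represent $grN_0$, and write $\lambda_{r'}^{\alpha*}x\lambda_r^\alpha=a_rc_{n_r}$ with $a_r\in A$. The formula
$$
\Pi(x):=\sum_{r\in R}e_{r',r}\otimes\pi(a_r)\otimes c_{n_r}
$$
defines the \textit{regular representation} of $\cA$ over any subbundle of $\cD_\infty$ that is closed under multiplication by the $c_n$. Its matrix entries are scalar multiples of the $c_n$. Hence every morphism $\varphi$, applied entrywise, satisfies
\begin{equation}\label{eq:nat}
\varphi(\Pi(x)k)=\Pi(x)\varphi(k)\qquad(k\in K(\cY)).
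\end{equation}

\begin{lem}\label{lem:reg}
Let $\cY=Y\rtimes\Gamma$ be $\cA$ or a separable crossed product subbundle of $\cB_\infty$, and let $\theta$ be a representation of $\cA$ over $\cY$. \ \\
(1) There are adjointable isometries $v_m$ of degree $\iota$ with $\|\Pi(x)v_m-v_m\theta(x)\|\to0$ for all $x\in\cA$. \ \\
(2) Let $(\varphi,\psi)$ be a pair over $\cY$. If $\varphi\oplus\theta$ and $\psi\oplus\theta$ are approximately unitarily equivalent through $U_0(K(\cY))$, then so are $\varphi\oplus\Pi$ and $\psi\oplus\Pi$.
\end{lem}
\begin{proof}
(1) Conjugating by $\mathrm{diag}(\lambda_{d_i})$, we may assume that $\theta$ acts on a trivially graded space $L$. We use Kasparov's theorem \cite[Theorem 6]{Kas}. Since $A$ is nuclear and $\pi$ extends to a faithful unital representation of $A^\sim$ of infinite multiplicity, it gives adjointable isometries $u\colon L\otimes Y\to H\otimes Y$ with $\|\pi(a)u-u\theta(a)\|$ arbitrarily small on a given finite subset of $A$. For the zero representation it gives isometries $u_0$ with $\|\pi(a)u_0\|$ arbitrarily small.

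Fix a finite set of elements $x\in\cA$. Choose a positive contraction $h\in A$ with $hx\approx x\approx xh$, then a finite set $S\subset R$ that is almost invariant in $\Gamma/N_0$, and then $u$ and $u_0$. Put
$$
v':=|S|^{-1/2}\sum_{r\in S}\delta_r\otimes u\,\theta(\lambda_r^{\alpha*}h),\qquad v'':=\delta_\iota\otimes u_0(1-\theta(h^2))^{1/2}.
$$
Both have degree $\iota$, and $v'^*v'+v''^*v''=1$. We have
$$
(\pi(a_r)\otimes c_{n_r})u\,\theta(\lambda_r^{\alpha*}h)\approx u\,\theta(a_rc_{n_r}\lambda_r^{\alpha*}h)=u\,\theta(\lambda_{r'}^{\alpha*}xh)\approx u\,\theta(\lambda_{r'}^{\alpha*}h)\theta(x).
$$
Almost invariance of $S$ gives $\Pi(x)v'\approx v'\theta(x)$. Also $\Pi(x)v''\approx0\approx v''\theta(x)$. Since $\Pi\oplus\Pi\cong\Pi$, the column with entries $v'$ and $v''$ is as required.

(2) Put $t_m:=1\oplus v_m$. For $w\in U_0(K(\cY))$, the unitary $w_m':=1+t_m(w-1)t_m^*$ lies in $U_0(K(\cY))$, and
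$$
w_m'(\varphi\oplus\Pi)(x)-(\psi\oplus\Pi)(x)w_m'-t_m\big(w(\varphi\oplus\theta)(x)-(\psi\oplus\theta)(x)w\big)t_m^*
$$
tends to zero by (1).
\end{proof}

The next lemma is where outerness outside $N_0$ and strict comparison are used.

\begin{lem}\label{lem:small}
For every countable set $X\subset\cE$ and positive contraction $e\in\cJ_\iota$, there is $s\in\cJ_\iota$ with $s^*xs=\rho(q(x))e$ for all $x\in X$.
\end{lem}
\begin{proof}
By the diagonal argument, it suffices to treat a finite set $X$ of contractions up to $5\varepsilon$, where $0<\varepsilon<1$, with $s^*s=e$.

First we find a positive element $a\in A$ of norm one with
\begin{equation}\label{eq:exc}
\|aya-\rho(y)a^2\|<\varepsilon\qquad(y\in q(X)).
\end{equation}
For all $y$ with degree in $N_0$, this is excision of $\omega$ \cite[Proposition 2.2]{AAP}. If $a$ works for some $y$ and $\eta$ is small, then so does every positive element $a'$ of norm one in the hereditary subalgebra generated by $(a-1+\eta)_+$, because $\|aa'-a'\|\leq\eta$. Let $y=b\lambda_g^\alpha$ with $g\notin N_0$. Since $A$ is simple and $\alpha_g$ is outer, every nonzero hereditary subalgebra contains a positive element $a'$ of norm one with $\|a'b\alpha_g(a')\|<\varepsilon$ \cite[Lemma 1.1]{K}. Treating these $y$ one at a time, we obtain (\ref{eq:exc}).

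Lift $a$ to a positive contraction $z\in\cE_\iota$. Replace $z$ by $(1-f)^{1/2}z(1-f)^{1/2}$, where $f$ is far out in an approximate unit of $\cJ_\iota$ that is quasicentral for $\cE$. Then $\|zxz-\rho(q(x))z^2\|<\varepsilon$ for $x\in X$. Represent $z$ by positive contractions $z_k$ and put $b_k:=(z_k-1+\varepsilon)_+$. Then $b_k$ converges in $\nu$ to $a_0:=(a-1+\varepsilon)_+\neq0$.

We claim that $\liminf_k\inf_{\tau\in\Delta_B}d_\tau(b_k)>0$. Otherwise $d_{\tau_k}(b_k)\to0$ along a subsequence, and so $\nu_{\tau_k}(a_0)\to0$. The set $\{d\in\cD_\iota\mid\nu_{\tau_k}(d)\to0\}$ is a $\nu$-closed ideal. It contains $A$ by simplicity, hence also $B$. This contradicts (\ref{eq:nu}).

By (\ref{eq:nu}), $e$ is represented by positive contractions $e_k$ with $\sup_\tau d_\tau(e_k)\to0$. For large $k$, strict comparison gives $s_k\in B$ with $s_k^*s_k=(e_k-1/k)_+$ and $s_ks_k^*\in\overline{b_kBb_k}$. Put $s:=(s_k)_k$. Then $s^*s=e$ and $\|zs-s\|\leq\varepsilon$. Therefore $s\in\cJ_\iota$ and $\|s^*xs-\rho(q(x))e\|<5\varepsilon$.
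\end{proof}

We call a separable subbundle $\cF\subset\cE$ \textit{admissible} if $q(\cF)=\cA$, $c_n\cF\subset\cF$ for all $n\in N_0$, and $\cI:=\cF\cap\cJ$ satisfies $\lambda_g^\beta\cI=\cI$ for all $g$. By enlarging countably many times, we see that every separable subset of $\cE$ lies in an admissible subbundle. The following is the main result of this section.

\begin{thm}\label{thm:abs}
Let $\cF$ be admissible, and let $\theta$ be a representation of $\cA$ over $\cI$. Put $x^\theta:=x\oplus\theta(q(x))$ for $x\in\cF$, and consider the bundle
$$
\cT_\theta:=\{(q(x),x^\theta+k)\mid x\in\cF,\ k\in K(\cI)\}\subset\cA\oplus M(K(\cI)).
$$
There is a morphism $\Omega\colon\cT_\theta\to\cE$ with $\Omega(q(x),x^\theta)=x$ for $x\in\cF$ and $q(\Omega(a,T))=a$ for $(a,T)\in\cT_\theta$.
\end{thm}
\begin{proof}
It suffices to find a morphism $\Omega_0\colon K(\cI)\to\cJ$ with
\begin{equation}\label{eq:omega}
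\Omega_0(y\oplus0)=y,\qquad x\Omega_0(k)=\Omega_0(x^\theta k)\qquad(y\in\cI,\ x\in\cF,\ k\in K(\cI)).
\end{equation}
Indeed, $\Omega(q(x),x^\theta+k):=x+\Omega_0(k)$ is then well defined by the first identity, and multiplicative by the second.

Assume first that $\theta=\Pi$. The diagonal argument gives a positive contraction $e\in\cJ_\iota$ that acts as a unit on $\cI$. By Lemma \ref{lem:small}, we can choose $s_1,s_2,\ldots\in\cJ_\iota$ inductively with
$$
s_l^*xs_m=\delta_{l,m}\,\rho(q(x))e\qquad(x\in\cF).
$$
(When choosing $s_m$, include in $X$ the elements $x^*s_ls_l^*x\in\cJ$ for $l<m$ and $x$ in a dense subset of $\cF$.) In particular $\cI s_m=0$. So we may define
$$
t(\delta_r\otimes\pi(a)\xi_m):=xs_m\in\cJ_r,\quad\text{where }x\in\cF_r\text{ and }q(x)=\lambda_r^\alpha a .
$$
We have $t(\zeta)^*t(\zeta')=\langle\zeta',\zeta\rangle e$ for such vectors, so $t$ is well defined and extends to a linear contraction on $\ell^2(R)\otimes H$. Let $(\zeta_i)_{i\geq1}$ be a homogeneous orthonormal basis. Represent $\cB_\infty$ faithfully on a Hilbert space and form the bounded row $T:=(1,t(\zeta_1),t(\zeta_2),\dots)$, which has degree $\iota$.

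For $x\in\cF$, the definition of $\Pi(q(x))$ gives $q(x)\lambda_r^\alpha a=\lambda_{r'}^\alpha a_ra\,c_{n_r}$. Since $c_{n_r}$ commutes with $s_m$, we obtain $xT=Tx^\Pi$. Moreover, $t(\zeta_i)^*t(\zeta_l)=\delta_{i,l}e$ and $\cI t(\zeta_i)=0$ imply $kT^*Tk'=kk'$ for $k,k'\in K(\cI)$. Hence $\Omega_0^\Pi(k):=TkT^*$ is a morphism into $\cJ$ satisfying (\ref{eq:omega}).

For general $\theta$, take $v_m$ from Lemma \ref{lem:reg}. The morphisms $k\mapsto\Omega_0^\Pi((1\oplus v_m)k(1\oplus v_m)^*)$ satisfy the first identity in (\ref{eq:omega}), and they satisfy the second in the limit $m\to\infty$. The diagonal argument finishes the proof.
\end{proof}

\section{Existence and uniqueness of lifts}\label{sec:lift}

A \textit{lift of $\cA$ to $\cB$} is a morphism $\varphi\colon\cA\to\cE$ with $q\circ\varphi=\id$. For lifts $\varphi$ and $\psi$ we write $\varphi\sim\psi$ if $\psi=\Ad(u)\circ\varphi$ for some $u\in U(\cJ)$.

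\begin{lem}\label{lem:eu}
Let $\cF$ be admissible. \ \\
(1) Let $(\theta_+,\theta_-)$ be a pair of representations of $\cA$ over $\cF$. If $\id_\cA\oplus q\theta_-$ and $0\oplus q\theta_+$ are approximately unitarily equivalent through $U_0(K(\cA))$, then a lift exists. \ \\
(2) Let $\varphi,\psi$ be lifts with values in $\cF$, and let $\theta$ be a representation over $\cI$. If $\varphi\oplus\theta$ and $\psi\oplus\theta$ are approximately unitarily equivalent through $U(K(\cI))$, then $\varphi\sim\psi$.
\end{lem}
\begin{proof}
(1) Unitaries in $U_0(K(\cA))$ lift to $U(K(\cF))$. So there are $w_m\in U(K(\cF))$ such that $\Theta_m:=\Ad(w_m)\circ(0\oplus\theta_+)$ satisfies $q\Theta_m(a)\to a\oplus q\theta_-(a)$ for $a\in\cA$. If $x\in\cF$ and $q(x)=a$, then $\Theta_m(a)-x\oplus\theta_-(a)$ lies in $K(\cF)$, and its image under $q$ tends to zero. Hence its distance from $K(\cI)$ tends to zero.

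Let all these operators act on the ideal $K(\cI)$. We obtain elements $(a,T_m(a))\in\cT_{\theta_-}$ with $\|T_m(a)-\Theta_m(a)\|\to0$. Put $\varphi_m(a):=\Omega(a,T_m(a))$, so that $q\varphi_m=\id$. Since $\Theta_m$ and $\Omega$ are morphisms, the maps $\varphi_m$ are contractive and satisfy all the identities of a morphism in the limit $m\to\infty$. The diagonal argument gives a lift.

(2) The morphism $\Omega$ sends $(a,\varphi(a)\oplus\theta(a))$ to $\varphi(a)$, and likewise for $\psi$. Its unitization sends $U(K(\cI))$ into $U(\cJ)$. Thus $\varphi$ and $\psi$ are approximately unitarily equivalent through $U(\cJ)$, and the diagonal argument gives $\varphi\sim\psi$.
\end{proof}

\begin{pro}\label{pro:contr}
Assume that $\alpha$ is $\W$-absorbing, or that it is outer and $KK^\Gamma$-contractible. Then a lift of $\cA$ to $\cB$ exists, and any two lifts are equivalent.
\end{pro}
\begin{proof}
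We claim that there are $w_m\in U_0(K(\cA))$ with
\begin{equation}\label{eq:triv}
\|w_m(x\oplus\Pi(x))w_m^*-0\oplus\Pi(x)\|\to0\qquad(x\in\cA).
\end{equation}
By Lemma \ref{lem:reg}(2), it suffices to show this for some representation $\theta$ in place of $\Pi$. In the outer case, apply Proposition \ref{pro:su}(2) to the pair $(\id_\cA,0)$.

In the $\W$-absorbing case we have $\cA\cong\cA'\otimes\W$, where $\cA'$ is a copy of $\cA$. Since $M(A)$ has trivial center, $c_n$ corresponds to a scalar multiple of $c_n'\otimes1$. Apply Proposition \ref{pro:su}(2), for the trivial group, to $(\id_\W,0)$. We obtain a representation $\theta_0$ and a path $(u_t)$. Put $\theta:=\id_{\cA'}\otimes\theta_0$, which respects the $c_n$. For large $T$, the unitary $1\otimes u_T$ gives the required approximation on a prescribed finite set of elementary tensors, but it is only a multiplier.

The function $s\mapsto u_{sT}-1$ belongs to $C_0(0,1]\otimes\K\otimes\W$. Functional calculus with a positive contraction $h\in\cA'_\iota$ in the first factor therefore gives a unitary $w(h)\in U_0(K(\cA))$. Let $h$ run through an approximate unit. Then $f(h)x\to f(1)x$ for $f\in C_0(0,1]$ and $x\in\cA'$, so $(w(h)-1\otimes u_T)(x\otimes1)\to0$. Hence $w(h)$ can replace $1\otimes u_T$, and the claim follows.

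Existence now follows from Lemma \ref{lem:eu}(1) with $\theta_\pm=\Pi$. Let $\varphi$ and $\psi$ be lifts, with values in an admissible $\cF$. Applying $\varphi$ to the difference in (\ref{eq:triv}) and using (\ref{eq:nat}), we get
$$
\varphi(w_m)(\varphi(x)\oplus\Pi(x))\varphi(w_m)^*\to0\oplus\Pi(x),
$$
and similarly for $\psi$. Since $q\varphi=q\psi$, the unitaries $\psi(w_m)^*\varphi(w_m)$ belong to $U(K(\cI))$. They approximately conjugate $\varphi\oplus\Pi$ to $\psi\oplus\Pi$, so Lemma \ref{lem:eu}(2) applies.
\end{proof}

\begin{pro}\label{pro:kk}
Assume that $\alpha$ and $\beta$ are outer. \ \\
(1) If $[\id_\cA]\in q_*(KK(\cA,\cE))$, then a lift exists. \ \\
(2) If $\varphi$ and $\psi$ are lifts with $[\varphi,\psi]=0$ in $KK(\cA,\cJ)$, then $\varphi\sim\psi$. \ \\
(3) For every lift $\varphi$ and every $y\in KK(\cA,\cJ)$, there is a lift $\psi$ with $[\psi,\varphi]=y$.
\end{pro}
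\begin{proof}
(1) By Proposition \ref{pro:su}(1), there is a pair $(\theta_+,\theta_-)$ over an admissible $\cF$ with $[q\theta_+,q\theta_-]=[\id_\cA]$. Then $[\id_\cA\oplus q\theta_-,0\oplus q\theta_+]=0$. By Proposition \ref{pro:su}(2) and Lemma \ref{lem:reg}(2), the pair $(\theta_+\oplus\Pi,\theta_-\oplus\Pi)$ satisfies the hypothesis of Lemma \ref{lem:eu}(1).

(2) The class already vanishes in $KK(\cA,\cI)$ for some admissible $\cF$ containing both images. Apply Proposition \ref{pro:su}(2) and Lemma \ref{lem:eu}(2).

(3) Choose an admissible $\cF\supset\varphi(\cA)$ and a pair $(\theta_+,\theta_-)$ over $\cI$ that represents $y$. Let $\Omega\colon\cT_{\theta_-}\to\cE$ be as in Theorem \ref{thm:abs}, and put $\psi(a):=\Omega(a,\varphi(a)\oplus\theta_+(a))$. This is a lift, and $\varphi(a)=\Omega(a,\varphi(a)\oplus\theta_-(a))$. On the corner $\cI\subset K(\cI)$, the map $\Omega$ is the inclusion into $\cJ$. Naturality gives $[\psi,\varphi]=y$.
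\end{proof}

Two intertwining arguments turn lifts into isomorphisms. The first is a version of intertwining through reindexings (cf.\ \cite[Section 4]{Sz2}).

\begin{lem}\label{lem:rect}
Let $\varphi$ be a lift with $r^*\varphi\sim\varphi$ for every reindexing $r^*$. Then there is $b\in U(\cD)$ such that $b\cA b^*\subset\cB$ and $j\circ\Ad(b)|_\cA$ is conjugate to some $r^*\varphi$ by a unitary in $U(\cB_\infty)$.
\end{lem}
\begin{proof}
Represent each $\varphi(x)$ by a sequence $(\varphi_k(x))_k$. Let $F\subset\cA$ be finite and let $\varepsilon>0$. For all sufficiently large $k$ and $l$ there is $u\in U(\cB)$ with $\nu(u-1)<\varepsilon$ and $\|u\varphi_l(x)u^*-\varphi_k(x)\|<\varepsilon$ on $F$. Otherwise two reindexings of $\varphi$ would be inequivalent.

Take increasing finite sets $F_m$ with dense union. We obtain $k_1<k_2<\cdots$ and $u_m\in U(\cB)$ with
$$
\nu(u_m-1)<2^{-m},\qquad\|u_m\varphi_{k_{m+1}}(x)u_m^*-\varphi_{k_m}(x)\|<2^{-m}\quad(x\in F_m).
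$$
The products $b_m:=u_1\cdots u_{m-1}$ converge in $\nu$ to some $b\in U(\cD)$. The sequence $b_m\varphi_{k_m}(x)b_m^*$ converges in norm in $\cB$ for $x\in\bigcup_mF_m$, and hence for all $x$, because $\varphi$ is contractive. Its $\nu$-limit is $bxb^*$.
\end{proof}

\begin{lem}\label{lem:one}
Suppose that $\cA\subset\cB$, and let $\psi$ be a lift of $\cB$ to $\cA$. Assume that $\psi|_\cA\sim j$ as lifts of $\cA$ to $\cA$, and that $\psi\sim j$ as lifts of $\cB$ to $\cB$. Then there is an isomorphism $\cA\to\cB$ that is a pointwise norm limit of maps $\Ad(v_k)|_\cA$ with $v_k\in U(\cB)$.
\end{lem}
\begin{proof}
We may assume that $\psi|_\cA=j$. Write $\psi=\Ad((u_k)_k)\circ j$ with $u_k\in U(\cB)$. Then $\|[u_k,x]\|\to0$ for $x\in\cA$, and $\mathrm{dist}(u_kyu_k^*,\cA)\to0$ for $y\in\cB$. These are the hypotheses of the one-sided intertwining argument \cite[Proposition 2.3.5]{Ro1} for the inclusion of the crossed product C$^*$-algebras. That argument produces an isomorphism $\lim_k\Ad(v_k)$, where each $v_k$ is a product of some of the $u_l^*$. This limit preserves degrees, so it is an isomorphism of bundles.
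\end{proof}

\section{Classification}\label{sec:cla}

All our classification results come from the following theorem.

\begin{thm}\label{thm:lift}
In the setting of Section \ref{sec:abs}, assume one of the following. \ \\
(a) Both $\alpha$ and $\beta$ satisfy the hypothesis of Proposition \ref{pro:contr}. \ \\
(b) The actions are outer, and some invertible $\kappa\in KK(\cA,\cB)$ satisfies $\kappa\cdot[i_B]=[i_A]$. \ \\
(c) The actions are outer, some $\kappa\in KK(\cA,\cB)$ is invertible, and $KK_*(\cA,\cB_\infty/\cJ)=0$. \ \\
Then there is an isomorphism $\Theta\colon\cA\to\cB$ that is a pointwise norm limit of maps $\Ad(v_k)|_\cA$ with $v_k\in U(\cD)$. In case (b), $\Theta$ induces $\kappa_*$ on $K_0(A)$.
\end{thm}
\begin{proof}
In case (a), Proposition \ref{pro:contr} and Lemma \ref{lem:rect} give $b\in U(\cD)$ with $b\cA b^*\subset\cB$. Replace $\cA$ by $b\cA b^*$; this preserves the setting. Proposition \ref{pro:contr} gives a lift of $\cB$ to $\cA$ and shows that it satisfies the hypotheses of Lemma \ref{lem:one}.

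We treat (b) and (c) together. Let $\cU\subset\cB_\infty$ be the bundle of $\nu$-Cauchy sequences in case (b), so that $\cU/\cJ=\cD$. In case (c) let $\cU:=\cB_\infty$. In both cases the image of $\kappa\cdot[j]\in KK(\cA,\cU)$ in $KK(\cA,\cU/\cJ)$ is $[i_A]$.

Step 1. By (K1), the boundary of $[i_A]$ in $KK_1(\cA,\cJ)$ is zero. By naturality, it equals the boundary of $[\id_\cA]$ for the extension $\cE$. Hence Proposition \ref{pro:kk}(1) gives a lift $\varphi_0$. The element $\kappa\cdot[j]-[\varphi_0]$ vanishes in $KK(\cA,\cU/\cJ)$, so it comes from $KK(\cA,\cJ)$. Proposition \ref{pro:kk}(3) now gives a lift $\varphi$ with $[\varphi]=\kappa\cdot[j]$ in $KK(\cA,\cU)$.

Step 2. We show that $[\varphi,r^*\varphi]=0$ for every reindexing. Note that $r^*j=j$. In case (b), the endomorphisms $\id$ and $r^*$ of $\cU$ agree modulo $\cJ$. So they induce a homomorphism $KK(\cA,\cU)\to KK(\cA,\cJ)$. It sends $[\varphi]$ to $[\varphi,r^*\varphi]$, and it sends $\kappa\cdot[j]$ to $\kappa\cdot[j,r^*j]=0$. In case (c), the map $KK(\cA,\cJ)\to KK(\cA,\cU)$ is injective by (K1), and it sends $[\varphi,r^*\varphi]$ to $\kappa\cdot([j]-[r^*j])=0$.

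By Proposition \ref{pro:kk}(2), Lemma \ref{lem:rect} applies. Replace $\cA$ by $b\cA b^*$, which does not change $[i_A]$. We now have an inclusion $i\colon\cA\to\cB$ with
\begin{equation}\label{eq:class}
[i]\cdot[j]=\kappa\cdot[j]\quad\text{in }KK(\cA,\cB_\infty).
\end{equation}

Step 3. Let $\cY$ be $\cA$ or $\cB$, and let $\cJ'\subset\cY_\infty$ be the ideal of $\nu$-null sequences. We claim that any lifts $\chi_1,\chi_2$ of $\cB$ to $\cY$ satisfy
\begin{equation}\label{eq:res}
[\chi_1i,\chi_2i]=\kappa\cdot[\chi_1,\chi_2]\quad\text{in }KK(\cA,\cJ').
\end{equation}
Applied termwise, $\chi_1$ and $\chi_2$ give morphisms $\cB_\infty\to(\cY_\infty)_\infty$ that agree modulo $\cJ'_\infty$. Apply the induced map $KK(\cA,\cB_\infty)\to KK(\cA,\cJ'_\infty)$ to (\ref{eq:class}). We find that the two sides of (\ref{eq:res}) have the same image under $j_*\colon KK(\cA,\cJ')\to KK(\cA,\cJ'_\infty)$.

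This map $j_*$ is injective. Indeed, let $\cX_0\subset\cJ'$ and $j(\cX_0)\subset\cX\subset\cJ'_\infty$ be separable subbundles. Evaluating representing sequences at the $l$-th coordinate gives maps $\cX\to\cJ'$. In the limit $l\to\infty$ they satisfy the identities of a morphism and invert $j$ on $\cX_0$. The diagonal argument gives a morphism $\cX\to\cJ'$ whose composition with $j$ is the inclusion of $\cX_0$. This proves injectivity, and hence (\ref{eq:res}).

Step 4. The hypotheses hold with $\cA$ and $\cB$ exchanged and $\kappa^{-1}$ in place of $\kappa$. (In case (c), note that $\cA_\infty$, $\cB_\infty$ and $\cD_\infty$ have the same quotient by the $\nu$-null sequences.) So Step 1 gives a lift $\chi$ of $\cB$ to $\cA$. By Proposition \ref{pro:kk}(3), there is a lift $\psi$ with $[\psi,\chi]=\kappa^{-1}\cdot[j,\chi i]$. By (\ref{eq:res}), $[\psi i,\chi i]=[j,\chi i]$, that is, $[\psi i,j]=0$.

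Now regard $\psi$ as a lift of $\cB$ to $\cB$. Then (\ref{eq:res}) gives $\kappa\cdot[\psi,j]=[\psi i,ji]=0$, and so $[\psi,j]=0$. By Proposition \ref{pro:kk}(2), Lemma \ref{lem:one} applies and gives $\Theta$. Finally, $\Theta$ and $i$ induce the same map on $K_0(A)$. This map is $\kappa_*$ by (\ref{eq:class}), because $K_0(B)\to K_0(B_\infty)$ is injective.
\end{proof}

\begin{thm}\label{thm:A}
Let $\alpha$ and $\beta$ be $\W$-absorbing actions of $\Gamma$, both on $\W$ or both on $\W\otimes\K$. \ \\
(1) The following are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ and $\beta$ are cocycle conjugate;
\item[(ii)] $N(\alpha)=N(\beta)$, and $\ta$ and $\tb$ are cocycle conjugate;
\item[(iii)] $(N(\alpha),N(\ta),\Lambda(\ta),\mathrm{mod}(\alpha))=(N(\beta),N(\tb),\Lambda(\tb),\mathrm{mod}(\beta))$.
\end{itemize}
(2) If $\Gamma$ is finite and the algebra is $\W$, then $\alpha$ and $\beta$ are conjugate if and only if (iii) holds and $i(\ta)=i(\tb)$.
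\end{thm}
\begin{proof}
(1) Clearly (i) implies (iii). Ocneanu's theorem shows that (iii) implies (ii), and Theorem \ref{thm:lift}(a) shows that (ii) implies (i).

(2) Necessity is clear. For the converse, Jones' theorem gives a conjugacy between $\ta$ and $\tb$. So we may apply Theorem \ref{thm:lift}(a) with $\lambda^\alpha=\lambda^\beta=\lambda$ and $\cD=M\rtimes\Gamma$, where $M$ is the II$_1$ factor. Write $\Theta(\lambda_g)=u_g\lambda_g$. It suffices to show that the cocycle $u$ is a coboundary, and we argue as in \cite[Section 3.1]{Jones} and \cite[Section 1.3]{Na8}. Put $e:=|\Gamma|^{-1}\sum_g\lambda_g$.

A trace $\tau'$ on $B\rtimes\Gamma$ restricts to a multiple of the tracial state $\tau$ of $B$. Hence it is bounded and $|\tau'(b\lambda_g)|\leq\|\tau'\|\|b\|_{2,\tau}$, so it extends to a normal trace on $M\rtimes\Gamma$. Since $\Theta=\lim_k\Ad(v_k)$, we have $\tau'(\Theta(he))=\tau'(he)$ for $h\in A$. Letting $h$ run through an approximate unit gives $\tau'(\Theta(e))=\tau'(e)$.

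The algebra $B\rtimes\Gamma$ is a finite direct sum of simple C$^*$-algebras \cite[Theorem 3.1]{Ri}. It absorbs $\W$ and embeds into $M_{|\Gamma|}(\W)$. So the summands are separable, nuclear, $\mathcal{Z}$-stable and stably projectionless. For such an algebra, multiplier projections on which all traces agree are equivalent \cite[Corollary 2.10]{Na0}. Thus there is $z\in M(B)\rtimes\Gamma$ with $z^*z=e$ and $zz^*=\Theta(e)$. Since $z=ze$, we can write $z=ve$ with $v\in M(B)$. Comparing coefficients in $vev^*=\Theta(e)$ gives $u_g=v\beta_g(v^*)$, and in particular $vv^*=1$. Finally, $ev^*ve=e$ says that the average of the projections $\beta_g(v^*v)$ is $1$. Hence $v$ is unitary.
\end{proof}

\begin{thm}\label{thm:B1}
For an outer action $\alpha$ of $\Gamma$ on $\W$ or $\W\otimes\K$, the following are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is $\W$-absorbing;
\item[(ii)] the restriction of $\alpha$ to every finite subgroup is $\W$-absorbing;
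\item[(iii)] $\alpha$ is $KK^\Gamma$-contractible.
\end{itemize}
\end{thm}
\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii) by (K2). Assume (iii). The actions $\alpha$ and $\alpha\otimes\id_\W$ are outer and $KK^\Gamma$-contractible. Their extensions to the factors have the same invariants, so these extensions are cocycle conjugate. Theorem \ref{thm:lift}(a) gives (i).
\end{proof}

\begin{cor}
If $\Gamma$ is torsion-free, then $(N(\ta),\Lambda(\ta),\mathrm{mod}(\alpha))$ is a complete cocycle conjugacy invariant for outer actions of $\Gamma$ on $\W$, and for those on $\W\otimes\K$.
\end{cor}

\begin{rem}
Outerness is needed in Theorem \ref{thm:B1}. There is an outer action $\sigma$ of $\mathbb{Z}_2$ on $\W$ that is not $\W$-absorbing \cite[Example 5.6 and Remark 5.7]{Na0}. As an action of $\mathbb{Z}$ it satisfies (ii) and (iii). If it satisfied (i), its generator would be conjugate to some $\Ad(u)\circ(\sigma\otimes\id_\W)$. Then $u(\sigma\otimes\id_\W)(u)$ would be a scalar, and a multiple of $u$ would define a $\mathbb{Z}_2$-cocycle, which is a contradiction.
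\end{rem}

\begin{thm}\label{thm:B2}
Let $\alpha$ and $\beta$ be outer actions of $\Gamma$ on $\W$, and assume that the restriction of $\alpha$ to every finite subgroup of $N(\ta)$ is $\W$-absorbing. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if they are $KK^\Gamma$-equivalent and $(N(\ta),\Lambda(\ta))=(N(\tb),\Lambda(\tb))$.
\end{thm}
\begin{proof}
Necessity is clear. Conversely, Ocneanu's theorem places us in the setting of Section \ref{sec:abs}, with $\cD_\iota=M$ the II$_1$ factor. Let $Q$ be the quotient of $\ell^\infty(M)$ by the $\|\cdot\|_2$-null sequences, with the action induced by $\tb$. By Theorem \ref{thm:lift}(c), it suffices to show that $KK_*^\Gamma(A,Q)=0$.

Put $N:=N(\ta)$ and $G:=\Gamma/N$. Let $\gamma$ be the Bernoulli action of $\Gamma$ on $\bar{\bigotimes}_GM$. This factor contains $L^\infty([0,1]^G)$, and $G$ acts essentially freely on $[0,1]^G$. Choose a separable unital invariant C$^*$-subalgebra $P\subset L^\infty([0,1]^G)$ that contains the indicator function of a fundamental domain for each finite subgroup of $G$. Let $H\subset\Gamma$ be a finite subgroup, and let $p\in P$ be such a function for its image in $G$. As an $H$-algebra, $A\otimes P$ is induced from the $(H\cap N)$-algebra $A\otimes pP$. The latter is $KK^{H\cap N}$-contractible by assumption. By (K2), $A\otimes P$ is $KK^\Gamma$-contractible.

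By Ocneanu's theorem, $\tb$ is cocycle conjugate to $\tb\otimes\gamma\otimes\gamma\otimes\cdots$. The $l$-th copy of $\gamma$ gives unital homomorphisms $\pi_l\colon P\to M$ that are asymptotically central and asymptotically equivariant in $\|\cdot\|_2$. Let $Q_0\subset Q$ be a separable invariant subalgebra. A sufficiently fast subsequence of $(\pi_l)_l$ defines a unital equivariant homomorphism $P\to Q\cap Q_0'$. Hence the inclusion of $Q_0$ into $Q$ factors through $Q_0\to Q_0\otimes P$. For $x\in KK_*^\Gamma(A,Q_0)$, the image of $x$ in $KK_*^\Gamma(A,Q_0\otimes P)$ is the product of the class of $A\to A\otimes P$ with $x\otimes[\id_P]$. This is zero, because $A\otimes P$ is $KK^\Gamma$-contractible.
\end{proof}

\begin{thm}\label{thm:C}
Let $\alpha$ and $\beta$ be outer actions of $\Gamma$ on simple separable nuclear $\mathcal{Z}$-stable C$^*$-algebras $A$ and $B$ with nonzero traces. \ \\
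(1) If $A$ and $B$ are non-unital, then $\alpha$ and $\beta$ are cocycle conjugate if and only if there are a tracial cocycle conjugacy $(\vartheta,U)$ and an invertible $\kappa\in KK^\Gamma(A,B)$ whose image in $KK^\Gamma(A,\overline{B})$ is $[(\vartheta|_A,U)]$. \ \\
(2) If $A$ and $B$ are unital, the same holds with the further requirements that $\kappa_*[1_A]=[1_B]$ and that $\vartheta$ identifies the tracial states of $A$ with those of $B$.
\end{thm}
\begin{proof}
A cocycle conjugacy extends to the completions, and its class serves as $\kappa$. This proves necessity. Sufficiency in (1) is Theorem \ref{thm:lift}(b).

For (2), normalize traces on $A\otimes\K$ and $B\otimes\K$ at $p:=1\otimes e_{11}$. Then $\vartheta\otimes\id_\K$ is $\nu$-isometric, so it extends to a tracial cocycle conjugacy for the stabilized actions. The condition on $\kappa$ is preserved. Theorem \ref{thm:lift}(b) gives an isomorphism $\Theta$ of the stabilized bundles with $[\Theta(p)]=[p]$ in $K_0(B)$. Since $B$ has stable rank one \cite{Ro2}, there is $v\in B\otimes\K$ with $v^*v=\Theta(p)$ and $vv^*=p$. Then $\Ad(v)\circ\Theta$ restricts to a bundle isomorphism from the corner $A\rtimes_\alpha\Gamma$ onto the corner $B\rtimes_\beta\Gamma$.
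\end{proof}

\end{document}
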